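\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\M}{\mathbb M}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calI}{\mathcal I}
\newcommand{\calK}{\mathcal K}
\newcommand{\calN}{\mathcal N}
\newcommand{\calV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathbf I}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dTV}{d_{\mathsf{TV}}}
\newcommand{\dKL}{d_{\mathsf{KL}}}
\newcommand{\ceq}{\approx_{\mathsf c}}

\title{Computational Hardness of Testing for\\ a Hidden Geometry in Random Graphs}
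\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random geometric graph on $k$ vertices, with latent points on the sphere $\mathbb S^{d-1}$, is planted in an Erd\H{o}s--R\'enyi graph on $n$ vertices with the same constant edge density. Counting signed triangles detects it when $d\ll k^6/n^3$, and exhaustive search detects it when $d\ll k^2$. Low-degree calculations have led to the conjecture that no efficient test exists between these thresholds.

We derive this conjecture, for all polynomial-time algorithms, from the planted clique conjecture for graphs and hypergraphs, whenever $d\gg k^{3/2}$ or $k\ll\sqrt n$. This covers the entire conjectured regime for $k\ge n^{2/3}$, and gives a statistical--computational gap at every polynomial size $k\ll n^{3/4}$. The remaining cases are left open. Under the partite form of the same assumption, we prove more for $k\gg n^{2/3}$ and $d\gg k^5/n^{7/3}$: the planted model is computationally indistinguishable from a geometric graph on \emph{all} $n$ vertices in dimension $d(n/k)^6$. This determines the exact limiting risk of the best efficient test in the critical window. It also yields a regime where the hidden geometry is easy to detect but hard to locate.

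The reduction runs Langevin dynamics for a Gram matrix supported on a set of vertices that it does not know. The clique instance supplies unbiased estimates of the drift, and their errors are absorbed into the noise of the dynamics.
\end{abstract}

\tableofcontents

\section{Introduction}

In a random geometric graph each vertex has a latent position, and two vertices are adjacent when their positions are close. The resulting dependence between edges weakens as the dimension $d$ grows \cite{DGLU11}. Bubeck, Ding, Eldan and R\'acz \cite{BDER16} showed that a dense geometric graph on $n$ vertices becomes indistinguishable from an Erd\H{o}s--R\'enyi graph at $d\asymp n^3$. The signed triangle count succeeds up to that threshold, so computation is no obstacle there.

The situation appears to change when only $k$ unknown vertices carry the geometry. This model was introduced independently by Silber, Oren-Loberman and Huleihel \cite{SOH26} and by Bok, Li and Yu \cite{BLY26}. Both papers place the statistical threshold at $d=k^2\vee k^6/n^3$, up to logarithmic factors. The signed triangle count attains the second term, but the only known tests attaining the first search over vertex sets. Both papers show that low-degree polynomials fail when
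\begin{equation}\label{eq:hard}
1\vee \frac{k^6}{n^3}\ll d\ll k^2,
\end{equation}
and predict that every efficient algorithm fails there too.

\subsection{Reducing to a planted geometric structure}

A low-degree bound concerns one class of tests. The standard way to rule out all efficient tests is an average-case reduction from a problem such as planted clique. For $k\ll\sqrt n$ this is easy. One draws latent points for all vertices and uses the clique instance to decide where the geometric edges are shown.

For $k\gg\sqrt n$ the reduction cannot draw the latent points in this way. Anyone who held them could compare the observed edges with the geometric ones. About $k^2$ extra agreements would stand out against fluctuations of order $n$, and the source problem would be solved. The reduction must therefore create geometric dependence on an unknown set without knowing the geometry. Matching the triangle count alone is also insufficient, because for $d\ll k^2$ the four-cycles inside the planted set are visible as well.

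\subsection{Main contributions}

Write $d=n^{\alpha+o(1)}$ and $k=n^{\beta+o(1)}$. Our hardness results are conditional on planted clique conjectures, stated in Section~\ref{sec:setup}. They are summarized in Figure~\ref{fig:phase}.
\begin{enumerate}
\item \emph{Hardness of detection.} No polynomial-time test is asymptotically better than guessing if $\alpha>\frac32\beta\vee(6\beta-3)$, or if $\beta<\frac12$. For $\beta\ge\frac23$ and for $\beta<\frac12$ this is the full predicted phase diagram.
\item \emph{Local geometry looks global.} For $\beta>\frac23$ and $\alpha>5\beta-\frac73$, no polynomial-time test distinguishes the planted model from a geometric graph on all $n$ vertices in dimension $d(n/k)^6$. This range extends into the regime where detection is easy.
\item \emph{The optimal efficient test.} For $\beta>\frac23$ the computational threshold is $d\asymp k^6/n^3$, with no logarithmic loss. In that window, the signed triangle count has the smallest limiting risk among all polynomial-time tests.
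\item \emph{A detection--recovery gap.} For $5\beta-\frac73<\alpha<2\beta\wedge(6\beta-3)$, detection is easy and the planted set can be recovered by exhaustive search, but no efficient algorithm finds a constant fraction of it. That recovery should have its own tradeoffs was anticipated in \cite[Sec.~6]{SOH26}.
\end{enumerate}
We do not obtain all of \eqref{eq:hard}. The triangle $\beta\ge\frac12$, $6\beta-3<\alpha\le\frac32\beta$, one sixth of the conjectured region by area, remains open.

\begin{figure}[t]
\centering
\begin{tikzpicture}[xscale=1.5,yscale=1.05,font=\footnotesize]
\filldraw[fill=gray!20] (0,0)--(4.5,3)--(6,6)--(0,6)--cycle;
\filldraw[fill=blue!18] (3,0)--(6,0)--(6,6)--cycle;
\filldraw[fill=red!30] (0,0)--(3,0)--(3,1.5)--(4,2)--(4.5,3)--cycle;
\filldraw[fill=white] (3,0)--(4,2)--(3,1.5)--cycle;
\filldraw[fill=green!55] (4,2)--(4.667,3.111)--(4.5,3)--cycle;
\draw[->] (0,0)--(6.3,0) node[right] {$\beta$};
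\draw[->] (0,0)--(0,6.3) node[above] {$\alpha$};
\draw[dotted] (4,0)--(4,2) (4.5,0)--(4.5,3);
\node[below] at (3,0) {$\frac12$};
\node[below] at (4,0) {$\frac23$};
\node[below] at (4.5,0) {$\frac34$};
\node[below] at (6,0) {$1$};
\node[left] at (0,2) {$1$};
\node[left] at (0,3) {$\frac32$};
\node[left] at (0,6) {$3$};
\node at (2.3,4) {Impossible};
\node at (2.1,0.6) {Hard};
\node at (5.3,1.6) {Easy};
\node at (3.3,1.25) {Open};
\end{tikzpicture}
\caption{Detection with $k=n^\beta$ and $d=n^\alpha$. The gray and blue regions are from \cite{SOH26,BLY26}. The red region is Theorem~\ref{thm:detect}. In the thin green region detection is easy, while recovery is possible but hard.}
\label{fig:phase}
\end{figure}

The method is as follows. Before thresholding, the planted model is a random matrix $Y$ with an explicit log-concave density. If $S$ is the planted set and $Y_S$ is the part of $Y$ indexed by $S$, the Langevin drift of this density is
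\[
-Y+Y_S^2/\sqrt d-Y_S^3/d+\cdots .
\]
Each term is a polynomial in the indicator of $S$, and hence a \emph{linear} function of a tensor power of that indicator. A hypergraph with a planted clique is a noisy observation of such a tensor power. It thus gives an unbiased estimate of the drift, whose error can be made Gaussian with a known covariance. If this covariance is smaller than that of the noise the dynamics must inject anyway, we inject only the difference, and the step is simulated exactly.

To reach $k\gg\sqrt n$, each hypergraph vertex governs a block of $\ell$ graph vertices. A source at its conjectured threshold then occupies $m\approx k^2/\ell$ vertices. Our main estimate shows that the error is small enough when $d\gg\ell^3\ge m$. Together with $m\le n$, this gives the conditions $d\gg k^{3/2}$ and $d\gg k^6/n^3$.

\subsection{Related work}

The closest papers are \cite{SOH26,BLY26}. To our knowledge, their low-degree bounds were the only previous evidence for hardness in \eqref{eq:hard}. Van der Poel, Mao and McKenna \cite{PMM26} study recovery of a planted geometric graph with a linear kernel. They give efficient algorithms, a low-degree bound for $k\ll\sqrt n$, and a triangle scan for partial recovery; our estimator is a capped version of that scan. For $k=n$, the sparse detection threshold is the subject of \cite{HMS26,DMSWX26}. Mao and Wee \cite{MW26} found the limiting risk in the dense critical window, and we use their result.

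Reductions from planted clique to statistical problems were developed in \cite{BR13,MaWu15,HWX15,BBH18}, among others. The hypergraph assumption is used in \cite{ZX18,LZ22}, and its partite form in \cite{BB20}. We borrow the conversion of bits to Gaussians and Gaussian cloning from \cite{MaWu15,BBH18}, and the expansion of vertices into blocks from \cite{HWX15,BBH18}. The overlapping patterns behind our second theorem follow the design matrices of Brennan and Bresler \cite{BB20}. Comparing with a mean-corrected null to obtain a detection--recovery gap is an idea of Bresler and Jiang \cite{BJ23}. Earlier reductions that handle dependent entries include \cite{BB20,BGP23}. The optimal efficient advantage for planted clique itself is studied in \cite{NR25}.

Langevin dynamics with noisy gradients \cite{WT11}, including the device of subtracting the gradient covariance from the injected noise \cite{VZT16}, is well known in sampling. We are not aware of an earlier use of it as an average-case reduction.

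\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix, and $\|\cdot\|_F$ for the Frobenius norm. The indicator vector of a set $S$ is $\one_S$. The standard normal density and distribution function are $\varphi$ and $\Phi$, and $z_q=\Phi^{-1}(1-q)$. Two sequences of laws are \emph{close} if their total variation distance tends to zero. The relation $a\lesssim b$ means $a\le Cb$ for a constant $C$, which may depend on $q$. In informal statements, $\ll$ means smaller by a power of $n$.

\section{Setup and Problem Statement}\label{sec:setup}

Fix $q\in(0,1)$, and assume throughout that $d=n^{\alpha+o(1)}$ and $k=n^{\beta+o(1)}$, with $\alpha>0$ and $0<\beta<1$. Let $t_{q,d}$ satisfy $\pr(\langle x,x'\rangle\ge t_{q,d})=q$ for independent uniform $x,x'\in\mathbb S^{d-1}$.

To sample from $\calG_d(n,k,q)$, choose a uniform $k$-set $\calK\subseteq[n]$ and independent uniform points $x_i\in\mathbb S^{d-1}$ for $i\in\calK$. Join $i,j\in\calK$ when $\langle x_i,x_j\rangle\ge t_{q,d}$. Join every other pair independently with probability $q$. We write $\calG_d(n,q)$ for the case $k=n$, and $\calG(n,q)$ for the Erd\H{o}s--R\'enyi law.

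\begin{definition}[Detection]
The detection problem is to test $\calH_0:\mathsf G\sim\calG(n,q)$ against $\calH_1:\mathsf G\sim\calG_d(n,k,q)$. The risk of a test $\calA$ is $\mathsf R(\calA)=\pr_{\calH_0}(\calA=1)+\pr_{\calH_1}(\calA=0)$.
\end{definition}

We write $\pr\ceq\mathbb Q$ if $\pr(\calA=1)-\mathbb Q(\calA=1)\to0$ for every randomized polynomial-time test $\calA$. As is customary for average-case reductions, algorithms know the parameters, compute with real numbers, and can draw Gaussian samples.

\begin{definition}[Hypergraphic planted clique]
In $\mathsf{HPC}_s(N,K,p)$, the null hypergraph contains each $s$-subset of $[N]$ independently with probability $p$. Under the alternative, all $s$-subsets of a uniform $K$-set $\calC$ are added. In the partite version, $[N]$ is divided into $K$ known parts of equal size, and $\calC$ has one uniform vertex from each.
\end{definition}

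\begin{conjecture}[See \cite{BBH18,ZX18,LZ22}]\label{conj:hpc}
Fix $s\ge2$, $p\in(0,1)$ and $\varepsilon>0$. If $N\to\infty$ and $K\le N^{1/2-\varepsilon}$, then every randomized polynomial-time test for $\mathsf{HPC}_s(N,K,p)$ has risk at least $1-o(1)$.
\end{conjecture}

\begin{conjecture}[See \cite{BB20}]\label{conj:partite}
The same holds for the partite version.
\end{conjecture}

The case $s=2$ of Conjecture~\ref{conj:hpc} is the planted clique conjecture. Apart from that case, we use the conjectures only with $s=5$ and $p=\frac12$.

\section{Main Results}

\paragraph{Hardness of detection.} Our first theorem gives the red region of Figure~\ref{fig:phase}. Its first item is the simple observation from the introduction, and its second is the main assertion.

\begin{theorem}[Computational lower bound]\label{thm:detect}
We have $\calG_d(n,k,q)\ceq\calG(n,q)$ in each of the following cases.
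\begin{enumerate}
\item $\beta<\frac12$, and Conjecture~\ref{conj:hpc} holds for $s=2$ and $p=q\wedge(1-q)$.
\item $\alpha>\frac32\beta\vee(6\beta-3)$, and Conjecture~\ref{conj:hpc} holds for $s=5$ and $p=\frac12$.
\end{enumerate}
\end{theorem}

Exhaustive search has vanishing risk when $\alpha<2\beta$ \cite{SOH26,BLY26}. So for every $\beta<\frac34$ there is an interval of $\alpha$ in which detection is possible but hard. By the statistical lower bounds of those papers, there is no such interval for $\beta\ge\frac34$.

\paragraph{Local and global geometry.} The next theorem describes what an efficient observer sees on both sides of the computational threshold.

\begin{theorem}[Local geometry looks global]\label{thm:global}
Assume Conjecture~\ref{conj:partite} for $s=5$ and $p=\frac12$. If $\beta>\frac23$ and $\alpha>5\beta-\frac73$, then
\[
\calG_d(n,k,q)\ceq\calG_{d'}(n,q),\qquad d'=\lceil d(n/k)^6\rceil .
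\]
\end{theorem}

The computational limits of the planted problem are therefore the statistical limits of the classical one. Put $\kappa_q=\varphi(z_q)/\sqrt{q(1-q)}$.

\begin{theorem}[Optimal efficient risk]\label{thm:risk}
Assume Conjecture~\ref{conj:partite} for $s=5$ and $p=\frac12$. Let $\beta>\frac23$ and $k^6/(n^3d)\to\lambda\in[0,\infty)$. Every polynomial-time test $\calA$ satisfies
\[
\liminf_{n\to\infty}\mathsf R(\calA)\ge 2\Phi\Big(-\kappa_q^3\sqrt{\lambda/24}\Big),
\]
and a threshold test on the signed triangle count attains this value.
\end{theorem}

For $\frac23<\beta<\frac34$ and $\lambda>0$, the risk of exhaustive search tends to zero. There the positive limit above is entirely due to the restriction on running time.

\paragraph{Recovery.} An estimator maps $\mathsf G\sim\calG_d(n,k,q)$ to a $k$-set $\widehat\calK$. Its overlap is $|\widehat\calK\cap\calK|/k$.

\begin{theorem}[Recovery]\label{thm:recover}\
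\begin{enumerate}
\item If $k^2/(d\log^2n)\to\infty$, some estimator has overlap tending to one in probability.
\item Under the hypotheses of Theorem~\ref{thm:detect}(2) or of Theorem~\ref{thm:global}, the overlap of every polynomial-time estimator tends to zero in probability.
\end{enumerate}
\end{theorem}

Signed triangles detect the geometry when $\alpha<6\beta-3$. Theorem~\ref{thm:recover} thus gives a detection--recovery gap on $5\beta-\frac73<\alpha<2\beta\wedge(6\beta-3)$, an interval that is nonempty for $\frac23<\beta<\frac79$.

\section{Proof of the Upper Bound}

We prove Theorem~\ref{thm:recover}(1). Let $\mathbf A$ be the adjacency matrix, and let $\mathsf T(i,j,l)=(\mathbf A_{ij}-q)(\mathbf A_{il}-q)(\mathbf A_{jl}-q)$. Condition on $\calK$. For distinct vertices of $\calK$, \cite[Lemmas 3 and 4]{BDER16} give
\[
\E\,\mathsf T(i,j,l)\ge c_q/\sqrt d,\qquad \E\,\mathsf T(i,j,l)\mathsf T(i,j,l')\lesssim 1/d,
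\]
with $c_q>0$. Set $\tau=\binom{k-1}2c_q/\sqrt d$. For a $k$-set $S$ define
\[
f_i(S)=\sum_{\{j,l\}\subseteq S\setminus\{i\}}\mathsf T(i,j,l),\qquad
\mathsf T_{\mathsf{cap}}(S)=\sum_{i\in S}\big(f_i(S)\wedge\tau\big),
\]
and let $\widehat\calK$ maximize $\mathsf T_{\mathsf{cap}}$.

Two triangles in $\calK$ that share only the vertex $i$ are independent given $x_i$. By rotation invariance their conditional means are constant, so they are uncorrelated. Hence $\operatorname{Var}f_i(\calK)\lesssim k^2+k^3/d=o(\tau^2)$. Since $\E f_i(\calK)\ge\tau$, the nonnegative variable $k\tau-\mathsf T_{\mathsf{cap}}(\calK)$ has mean $o(k\tau)$.

For every $S$ we have
\[
\mathsf T_{\mathsf{cap}}(S)\le\tau|S\cap\calK|+R(S),\qquad R(S)=\sum_{i\in S\setminus\calK}f_i(S).
\]
Order $S$ with $S\cap\calK$ first, and group the triangles in $R(S)$ by their last vertex, which lies outside $\calK$. This gives $R(S)=\sum_{i\in S\setminus\calK}Q_i$. Given the edges among earlier vertices, $Q_i$ is a quadratic form in the independent, centered, bounded variables $\mathbf A_{ij}-q$. Its matrix has zero diagonal and Frobenius norm at most $3k$. The Hanson--Wright inequality \cite[Thm.~6.2.1]{Ver18} shows that $Q_i/k$ has a uniformly exponential conditional tail. So $e^{cQ_i/k}$ has conditional mean at most $2$ for some $c>0$, and $\E e^{cR(S)/k}\le2^k$.

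A union bound over at most $n^k$ sets now gives $\max_SR(S)\lesssim k^2\log n=o(k\tau)$ with probability $1-o(1)$. Therefore, with probability $1-o(1)$,
\[
(1-o(1))k\tau\le\mathsf T_{\mathsf{cap}}(\calK)\le\mathsf T_{\mathsf{cap}}(\widehat\calK)\le\tau|\widehat\calK\cap\calK|+o(k\tau),
\]
which proves the claim.\qed

\section{Proofs of Lower Bounds}

\subsection{The reduction}

Let $\ell\to\infty$ and $L=\log\ell$. Partition $[m]$ into blocks $B_a$, $a\in\calI$, where $|\calI|\le\ell^2$. All blocks have size $\ell$, except for at most two that are smaller and possibly empty. In particular $m\le\ell^3$. The source problem is $\mathsf{HPC}_5(N,K,\frac12)$, in either version.

\begin{definition}[Design]
A design consists of $\rho\in\{0,k/m\}$ and $P\in\R^{\calI\times N}$ with the following property. For every clique $\calC$ that the source allows, $\rho\one+P\one_\calC$ is the indicator vector of a family of blocks whose union $S(\calC)$ has exactly $k$ vertices.
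\end{definition}

Apart from Theorem~\ref{thm:detect}(1), all our lower bounds come from the next statement, which is unconditional.

\begin{prop}\label{prop:main}
Let $K\ge10$, $K^2\le N\le\ell^{O(1)}$ and $k\ge\ell$. Given a design, let $\Lambda\ge1\vee\|P\|$ and $w\ge\Lambda\vee\rho\ell\vee(k/\ell^2)$. Suppose that
\begin{equation}\label{eq:main}
d\ge\ell^3\Lambda^2w^4(N/K^2)^5L^6 .
\end{equation}
Then there is a randomized polynomial-time map from hypergraphs on $[N]$ to graphs on $[m]$ with the following properties.
\begin{enumerate}
\item Given that the clique is $\calC$, the output is close to $\calG_d(m,k,q)$ conditioned on $\calK=S(\calC)$, uniformly in $\calC$.
\item Under the null, the output is close to $\calG(m,q)$ if $\rho=0$, and to $\calG_{d'}(m,q)$ with $d'=\lceil d/\rho^6\rceil$ if $\rho=k/m$.
\end{enumerate}
\end{prop}

Section~\ref{sec:ideal} analyzes an ideal Markov chain that knows the planted set. Section~\ref{sec:linear} writes an approximation of its drift as an affine function of the hyperedge indicators of the clique. Section~\ref{sec:simulate} simulates the chain from the hypergraph.

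Let $\M$ be the space of symmetric $m\times m$ matrices with zero diagonal. We identify it with $\R^{\binom m2}$ and write $|Y|^2=\sum_{i<j}Y_{ij}^2$. The matrix $Y_S$ is $Y$ with all entries outside $S\times S$ set to zero. For $a,b\in\calI$, the $B_a\times B_b$ submatrix of $Y$ is $Y_{ab}$. A superscript $\circ$ sets the diagonal of a matrix to zero; on a $B_a\times B_b$ matrix with $a\ne b$ it does nothing. Finally, $\Gamma(Y)$ is the graph whose edges are the pairs with $Y_{ij}\ge z_q$.

We use the matrix Chernoff bound \cite[Thm.~1.1]{Tro12} in the following form. If $y_i\in\R^D$ are independent and $\|y_i\|^2\le R$, then
\begin{equation}\label{eq:chernoff}
\pr\Big(\Big\|\sum_iy_iy_i^\top\Big\|\ge t\Big)\le D\,2^{-t/R}
\qquad\text{for }t\ge2e\Big\|\sum_i\E y_iy_i^\top\Big\|.
\end{equation}

\subsection{Langevin dynamics for the planted Gram matrix}\label{sec:ideal}

In this subsection $S$ is any union of blocks, $k=|S|$, and we assume only that
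\begin{equation}\label{eq:standing}
k\ge\ell,\qquad d\ge L^2\big(\ell^3\vee k^2/\ell\big).
\end{equation}
In particular $k/d\to0$. Put $\eta=1-(k+1)/d$. Choose a smooth $V:\R\to\R$ with $\frac12\le V''\le\frac32$ such that
\[
V(x)=\eta d\big[x/\sqrt d-\log(1+x/\sqrt d)\big]\qquad\text{for }|x|\le\sqrt d/20 .
\]
This is possible because the right side has second derivative $\eta(1+x/\sqrt d)^{-2}$. Let $g(x)=x-V'(x)$, so that $g(0)=0$ and $|g'|\le\frac12$. On the above interval $g(x)=x-\eta x/(1+x/\sqrt d)$. Its Taylor polynomial of degree four is
\begin{equation}\label{eq:psi}
\psi(x)=\sum_{j=1}^4\psi_jx^j=\frac{k+1}d\,x+\eta\Big(\frac{x^2}{\sqrt d}-\frac{x^3}d+\frac{x^4}{d^{3/2}}\Big).
\end{equation}
For $|x|\lesssim\sqrt k$ we have
\begin{equation}\label{eq:taylor}
g(x)=x^2/\sqrt d+O(k^{3/2}/d),\qquad g(x)=\psi(x)+O(k^{5/2}/d^2).
\end{equation}

Let $\pi$ be the law on $\M$ with density proportional to $e^{-U}$, where
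\[
U(Y)=\tfrac12\tr V(Y_S)+\tfrac12|Y-Y_S|^2 .
\]
Then $\nabla U(Y)=Y-F(Y)$, where $F(Y)=g(Y_S)^\circ$. If the symmetric matrices $X,X'$ have eigenpairs $(\lambda_i,u_i)$ and $(\lambda'_j,u'_j)$, then
\[
\|g(X)-g(X')\|_F^2=\sum_{i,j}\big(g(\lambda_i)-g(\lambda'_j)\big)^2\langle u_i,u'_j\rangle^2\le\tfrac14\|X-X'\|_F^2 .
\]
So $F$ is $\frac12$-Lipschitz, and $\frac12\Id\preceq\nabla^2U\preceq\frac32\Id$.

Set $h=\ell^{-7}$ and $T=\lceil14L/h\rceil$. The \emph{ideal chain} for $(S,d)$ is
\begin{equation}\label{eq:ideal}
Y_{t+1}=(1-h)Y_t+hF(Y_t)+\sqrt{2h}\,G_t,\qquad 0\le t<T,
\end{equation}
where $Y_0,G_0,G_1,\dots$ are independent standard Gaussian elements of $\M$.

\begin{lemma}[Regularity]\label{lem:regular}
There is an absolute constant $C$ such that, with probability $1-o(1)$, each $Y=Y_t$ with $t\le T$ satisfies
\begin{gather}
\|Y_S\|\le C\sqrt k,\qquad\|Y\|\le C\ell^{3/2},\qquad\|Y_{ab}\|\le C\sqrt\ell,\label{eq:R1}\\
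\Big\|\Big(\sum_{c\in\calI}u_cY_{ac}Y_{cb}\Big)^{\!\circ}\Big\|_F\le CL\ell^{3/2}\|u\|\label{eq:R2}
\end{gather}
for all $a,b\in\calI$ and all $u\in\R^\calI$.
\end{lemma}

We call such matrices \emph{regular}.

\begin{proof}
Write $Y_t=Z_t+\Delta_t$, where $Z_t$ solves \eqref{eq:ideal} with $F=0$, the same start and the same noise. Then $Z_t$ has independent centered Gaussian entries with a common variance in $[1,1+h]$, and
\begin{equation}\label{eq:Delta}
\Delta_t=\sum_{s<t}h(1-h)^{t-1-s}F(Y_s).
\end{equation}
The weights sum to at most one, and $\Delta_t$ is supported on $S\times S$.

\emph{The Gaussian part.} Let $Z=Z_t$. Each event in this step fails with probability $\ell^{-\omega(1)}$, so we may take a union bound over $t$ and over all indices. The standard norm bound for Gaussian matrices \cite[Sec.~4.4]{Ver18} gives \eqref{eq:R1} for $Z$, with a constant $C_0$. Bernstein's inequality gives
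\begin{equation}\label{eq:entries}
|(Z_S^2)_{ij}|\le L\sqrt k\qquad\text{for }i\ne j.
\end{equation}

Fix $a,b$. For $c\notin\{a,b\}$, regard $y_c=(Z_{ac}Z_{cb})^\circ$ as a vector of dimension at most $\ell^2$. These vectors are independent and centered. The coordinates of $y_c$ have variance at most $4\ell$. They are uncorrelated, except that coordinates $(i,j)$ and $(j,i)$ coincide when $a=b$. Hence
\[
\Big\|\sum_c\E y_cy_c^\top\Big\|\le8\ell|\calI|\le8\ell^3 .
\]
Under \eqref{eq:R1} we have $\|y_c\|^2\le C_0^4\ell^3$. Apply \eqref{eq:chernoff} with $t=L^2\ell^3$ to the vectors $y_c\one\{\|y_c\|^2\le C_0^4\ell^3\}$. It gives $\|\sum_cu_cy_c\|\le L\ell^{3/2}\|u\|$ for all $u$. The terms with $c\in\{a,b\}$ add $O(\ell^{3/2}\|u\|)$. Thus $Z$ satisfies \eqref{eq:R2}.

\emph{The perturbation.} Suppose that $\|(Y_s)_S\|\le(C_0+1)\sqrt k$ for all $s<t$. Since $\|X^\circ\|\le2\|X\|$, equations \eqref{eq:taylor}, \eqref{eq:Delta} and \eqref{eq:standing} give
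\[
\|\Delta_t\|\lesssim k/\sqrt d\le\sqrt\ell/L .
\]
For large $\ell$ we get $\|\Delta_t\|\le\sqrt\ell\le\sqrt k$. By induction these bounds hold for all $t$, and \eqref{eq:R1} follows.

It follows also that $\|(Y_s)_S^2-(Z_s)_S^2\|\lesssim k^{3/2}/\sqrt d$. By \eqref{eq:taylor},
\[
F(Y_s)=\big((Z_s)_S^2\big)^\circ/\sqrt d+E_s,\qquad\|E_s\|\lesssim k^{3/2}/d .
\]
A block has at most $\ell^2$ entries and rank at most $\ell$. So \eqref{eq:Delta} and \eqref{eq:entries} give
\[
\max_{a,b}\|(\Delta_t)_{ab}\|_F\lesssim\delta,\qquad\delta=L\ell\sqrt{k/d}+\sqrt\ell\,k^{3/2}/d .
\]
Now drop the index $t$. The difference $Y_{ac}Y_{cb}-Z_{ac}Z_{cb}=\Delta_{ac}Y_{cb}+Z_{ac}\Delta_{cb}$ has Frobenius norm $O(\delta\sqrt\ell)$. It vanishes unless $B_c\subseteq S$, which holds for at most $3k/\ell$ indices $c$. By Cauchy--Schwarz, replacing $Z$ by $Y$ changes the left side of \eqref{eq:R2} by at most a constant times
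\[
\delta\sqrt k\,\|u\|=\big(L\ell k/\sqrt d+\sqrt\ell\,k^2/d\big)\|u\|\le2\ell^{3/2}\|u\|,
\]
where we used $k^2/d\le\ell/L^2$.
\end{proof}

\begin{lemma}[Output of the ideal chain]\label{lem:output}
The law of $\Gamma(Y_T)$ is close to $\calG_d(m,k,q)$ conditioned on $\calK=S$.
\end{lemma}

\begin{proof}
We first compare $Y_T$ with $\pi$. Suppose $\sigma_0\Id\preceq\nabla^2U\preceq\sigma_1\Id$ on $\R^D$. The Bakry--\'Emery criterion \cite{BE85} gives the log-Sobolev inequality $\dKL(\mu\|\pi)\le\frac1{2\sigma_0}\E_\mu|\nabla\log(\mu/\pi)|^2$. For $h\le\sigma_0/(4\sigma_1^2)$, Vempala and Wibisono \cite[Thm.~1]{VW19} then show that
\[
\dKL(Y_T\|\pi)\le e^{-\sigma_0hT}\dKL(Y_0\|\pi)+8hD\sigma_1^2/\sigma_0 .
\]
Here $\sigma_0=\frac12$, $\sigma_1=\frac32$ and $D\le\ell^6$. The log-Sobolev inequality gives $\dKL(Y_0\|\pi)\le\E|F(Y_0)|^2\le D$. So $\dKL(Y_T\|\pi)=O(1/\ell)$.

Next, let $\nu$ be the law of the matrix in $\M$ with entries $\sqrt d\langle x_i,x_j\rangle$ on $S$ and independent standard Gaussians elsewhere. The Gram matrix $R$ of $k\le d$ independent uniform unit vectors has density proportional to $(\det R)^{(d-k-1)/2}$ on the positive definite matrices with unit diagonal \cite[Thm.~5.1.3]{Mui82}. On the event $\mathcal E=\{\|Y_S\|\le\sqrt d/20\}$, the identity $\tr Y_S=0$ gives
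\[
\det(\Id+Y_S/\sqrt d)^{(d-k-1)/2}=\exp\big(-\tfrac12\tr V(Y_S)\big).
\]
Hence $\nu$ and $\pi$ have the same conditional law given $\mathcal E$.

Lemma~\ref{lem:regular} and the first step give $\pi(\mathcal E)\to1$. For a $k\times d$ standard Gaussian matrix $X$, we have $\|XX^\top/d-\Id\|\lesssim\sqrt{k/d}$ with probability $1-o(1)$ \cite[Thm.~4.6.1]{Ver18}. Normalizing the rows of $X$ preserves this bound, so $\nu(\mathcal E)\to1$. Thus $\nu$ is close to $\pi$.

Finally we adjust the threshold. Let $E\in\M$ have entries $z_q-\sqrt d\,t_{q,d}$ on $S$ and zero elsewhere. The planted graph has exactly the law of $\Gamma(Y+E)$ with $Y\sim\nu$. The law of $\sqrt d\langle x_i,x_j\rangle$ is within $O(1/d)$ of $\calN(0,1)$ in total variation \cite{DF87}, so the entries of $E$ are $O(1/d)$. For $Y\sim\pi$ we have $\E\nabla U(Y)=0$, and therefore
\[
\dKL(Y+E\,\|\,Y)=\E[U(Y+E)-U(Y)]\le\tfrac34|E|^2\lesssim k^2/d^2\to0 .
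\]
Pinsker's inequality and the triangle inequality finish the proof.
\end{proof}

\subsection{The drift as a function of the clique}\label{sec:linear}

We return to the setting of Proposition~\ref{prop:main}. Since $k\le w\ell^2$, condition \eqref{eq:main} implies \eqref{eq:standing}. Fix a clique $\calC$, and put $S=S(\calC)$ and $\xi=\rho\one+P\one_\calC$. Let $\theta\in\R^{\binom{[N]}5}$ have coordinates $\theta_e=\one\{e\subseteq\calC\}$.

\begin{lemma}\label{lem:tensor}
For $2\le j\le5$ there is an efficiently computable matrix $J_j$, not depending on $\calC$, such that
\[
\xi^{\otimes j}=(\rho\one)^{\otimes j}+J_j\theta,\qquad\|J_j\|\lesssim(N/K^2)^{5/2}\Lambda w^{j-1}.
\]
\end{lemma}

The proof is in Appendix~\ref{app}. For $1\le j\le4$ and $u\in\R^{\calI^{j-1}}$, put
\[
X^j_{ab}(u)=\sum_{c_1,\dots,c_{j-1}}u_{c_1\dots c_{j-1}}Y_{ac_1}Y_{c_1c_2}\cdots Y_{c_{j-1}b}.
\]
For $j=1$ this means $uY_{ab}$ with $u$ a scalar. Define a linear map $W_j(Y):\R^{\calI^{j+1}}\to\M$ as follows. Given $u$, form the matrix whose $(a,b)$ block is $X^j_{ab}(u_{a,\cdot,b})$, and take its entries above the diagonal. Block multiplication gives
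\[
W_j(Y)\,\xi^{\otimes(j+1)}=(Y_S^j)^\circ,\qquad W_j(Y)\,(\rho\one)^{\otimes(j+1)}=\rho^{j+1}(Y^j)^\circ .
\]
Consequently
\begin{equation}\label{eq:affine}
\psi(Y_S)^\circ=F_0(Y)+M(Y)\theta,
\end{equation}
where
\[
F_0(Y)=\rho\,\psi(\rho Y)^\circ,\qquad M(Y)=\sum_{j=1}^4\psi_jW_j(Y)J_{j+1}.
\]
Both $F_0(Y)$ and $M(Y)$ can be computed in polynomial time without knowing $\calC$.

\begin{lemma}[Sensitivity of the drift]\label{lem:norm}
If $Y$ is regular, then $\|M(Y)\|\lesssim L^{-2}$.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{eq:W}
\|W_1(Y)\|\lesssim\ell,\qquad\|W_j(Y)\|\lesssim L\ell^{3(j-1)/2}\quad\text{for }j=2,3,4.
\end{equation}
Different pairs $(a,b)$ use disjoint input coordinates. So it suffices to bound $\|X^j_{ab}(u)^\circ\|_F$ for each pair and each unit vector $u$. The case $j=1$ follows from \eqref{eq:R1}, and the case $j=2$ is \eqref{eq:R2}.

For larger $j$ we use the recursion $X^{j+1}_{ab}(u)=\sum_cY_{ac}X^j_{cb}(u_{c,\cdot})$, together with the bound
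\begin{equation}\label{eq:stack}
\Big\|\sum_cY_{ac}Q_c\Big\|_F\le\|Y\|\Big(\sum_c\|Q_c\|_F^2\Big)^{1/2},
\end{equation}
valid for arbitrary matrices $Q_c$. In $X^3_{ab}(u)$, the terms with $c\ne b$ contribute $O(\ell^{3/2}\cdot L\ell^{3/2})$ by \eqref{eq:stack} and \eqref{eq:R2}. The term $c=b$ involves a diagonal, which \eqref{eq:R2} does not control. For it, the triangle inequality and $|\calI|\le\ell^2$ give
\[
\|X^2_{bb}(u_{b,\cdot})\|_F\lesssim\ell^{3/2}\sum_c|u_{bc}|\le\ell^{5/2}.
\]
This matrix is multiplied by the single block $Y_{ab}$, of norm $O(\sqrt\ell)$. Hence $\|X^3_{ab}(u)\|_F\lesssim L\ell^3$ for all $a,b$, with the diagonal included. One more use of \eqref{eq:stack} gives the case $j=4$, proving \eqref{eq:W}.

Let $\epsilon=w\sqrt{\ell^3/d}$, which is at most one. By \eqref{eq:psi}, \eqref{eq:W} and Lemma~\ref{lem:tensor},
\[
\|M(Y)\|\lesssim(N/K^2)^{5/2}\Lambda\Big[\frac{k\ell w}d+Lw(\epsilon+\epsilon^2+\epsilon^3)\Big].
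\]
The first term in the bracket is at most $\epsilon^2$. So $\|M(Y)\|\lesssim(N/K^2)^{5/2}\Lambda Lw\epsilon$, which is at most $L^{-2}$ by \eqref{eq:main}.
\end{proof}

\subsection{Simulating the dynamics}\label{sec:simulate}

Under the null we set $\theta=0$. The next lemma is standard \cite{MaWu15,BBH18}, and a proof is included in Appendix~\ref{app}.

\begin{lemma}[Gaussian copies]\label{lem:copies}
From the hypergraph one can compute, in polynomial time, vectors $H_0,\dots,H_{T-1}$ whose joint law is close to that of $T$ independent samples from $\calN(\theta,TL^2\Id)$. This holds under the null, and uniformly over $\calC$ under the alternative.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
The reduction computes the vectors of Lemma~\ref{lem:copies} and draws a standard Gaussian $\widehat Y_0\in\M$. At step $t$ it sets $M_t=M(\widehat Y_t)$ if $\|M(\widehat Y_t)\|^2\le1/(8L^3)$, and $M_t=0$ otherwise. With a fresh standard Gaussian $G_t\in\M$, it then sets
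\[
\widehat Y_{t+1}=(1-h)\widehat Y_t+hF_0(\widehat Y_t)+hM_tH_t+\big(2h\Id-h^2TL^2M_tM_t^\top\big)^{1/2}G_t .
\]
The square root exists because $hT\le15L$. The output is $\Gamma(\widehat Y_T)$.

At a cost of $o(1)$ in total variation, we may take the $H_t$ to be exactly independent Gaussians. The covariances of the last two terms add up to $2h\Id$. Thus, for fixed $\theta$, the process $(\widehat Y_t)$ has \emph{exactly} the law of \eqref{eq:ideal} with $F$ replaced by a function $\widehat F$, where $\widehat F(\widehat Y_t)=F_0(\widehat Y_t)+M_t\theta$.

Suppose that an ideal chain $(Y_t)$ has $|F-\widehat F|\le\delta$ on its regular matrices. We claim that
\begin{equation}\label{eq:compare}
\dTV(Y_T,\widehat Y_T)\le o(1)+\delta\sqrt{hT/8}.
\end{equation}
Consider a third chain that uses $F$ on regular matrices and $\widehat F$ elsewhere. By Lemma~\ref{lem:regular}, it can be coupled to agree with $(Y_t)$ with probability $1-o(1)$. By the chain rule, its relative entropy with respect to $(\widehat Y_t)$ is at most $T(h\delta)^2/(4h)$. Pinsker's inequality gives \eqref{eq:compare}. It remains to check three cases.

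\emph{The alternative.} Use the ideal chain for $(S(\calC),d)$. By Lemma~\ref{lem:norm}, for large $\ell$ the cutoff in $M_t$ is inactive at regular matrices. There \eqref{eq:affine} gives $\widehat F(Y)=\psi(Y_S)^\circ$. Since $Y_S$ has at most $k$ nonzero eigenvalues, \eqref{eq:taylor} yields
\[
|F(Y)-\widehat F(Y)|\lesssim k^3/d^2\le w^3\ell^6/d^2\le L^{-12}.
\]
Now \eqref{eq:compare} and Lemma~\ref{lem:output} prove the first assertion.

\emph{The null with $\rho=0$.} Here $\widehat F=0$. So $\widehat Y_T$ has independent centered Gaussian entries with variance in $[1,1+h]$. Its relative entropy with respect to the standard Gaussian is $O(m^2h^2)=o(1)$. Hence the output is close to $\calG(m,q)$.

\emph{The null with $\rho=k/m$.} Here $\widehat F=F_0$. Use the ideal chain for $([m],d')$. Condition \eqref{eq:standing} holds for this pair, because $d'\ge d/\rho^2\ge L^6\ell^5$ and $m\le\ell^3$. Let $\tilde g$ be its function $g$. For $|x|\lesssim\sqrt m$, equation \eqref{eq:taylor} gives
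\[
\tilde g(x)=x^2/\sqrt{d'}+O(m^{3/2}/d')=\rho^3x^2/\sqrt d+O(\rho^6m^{3/2}/d).
\]
On the other hand, \eqref{eq:psi} with $k=\rho m$ and $m\le d$ gives
\[
\rho\,\psi(\rho x)=\rho^3x^2/\sqrt d+O(\rho^3m^{3/2}/d).
\]
On regular matrices the two drifts therefore differ by at most a constant times
\[
\rho^3m^2/d=\rho k^2/d\le w^3\ell^3/d\le L^{-6}.
\]
By \eqref{eq:compare} and Lemma~\ref{lem:output}, the output is close to $\calG_{d'}(m,q)$.
\end{proof}

\subsection{Hardness of detection}

\begin{proof}[Proof of Theorem~\ref{thm:detect}]
For the first item, take an instance of $\mathsf{HPC}_2(n,k,p)$ with $p=q\wedge(1-q)$. Independently draw the adjacency matrix $\sigma$ of a graph from $\calG_d(n,q)$. If $ij$ is an edge of the instance, output $\sigma_{ij}$. Otherwise output a Bernoulli variable with mean $(q-p\sigma_{ij})/(1-p)\in[0,1]$. Given $\sigma$ and the clique, the pairs not contained in the clique are independent with mean $q$, and the pairs inside it copy $\sigma$. The two hypotheses are thus mapped exactly to $\calH_0$ and $\calH_1$.

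For the second item, the assumption on $\alpha$ lets us choose $\gamma$ with
\[
\tfrac\beta2\vee(2\beta-1)<\gamma<\tfrac\alpha3\wedge\beta .
\]
For a small fixed $\varepsilon>0$, set $\ell=\lfloor n^\gamma\rfloor$, $K=\lfloor k/\ell\rfloor$ and $N=\lceil K^2n^\varepsilon\rceil$. Conjecture~\ref{conj:hpc} applies to these $N$ and $K$. Take blocks $B_1,\dots,B_N$ of size $\ell$ and a block $B_0$ of size $k-K\ell$. If $\varepsilon$ is small and $n$ is large, then
\[
|\calI|=n^{2\beta-2\gamma+\varepsilon+o(1)}\le\ell^2,\qquad m=n^{2\beta-\gamma+\varepsilon+o(1)}\le n,\qquad k\le\ell^2 .
\]
Let $\rho=0$, and let column $v$ of $P$ be $e_v+e_0/K$, where the $e_a$ are the coordinate vectors of $\R^\calI$. This is a design, and we may take $\Lambda=w=(1+N/K^2)^{1/2}$. The right side of \eqref{eq:main} is $n^{3\gamma+8\varepsilon+o(1)}$, which is at most $d$ for small $\varepsilon$.

Apply Proposition~\ref{prop:main}. Add $n-m$ vertices, join each new pair independently with probability $q$, and permute all vertices uniformly. The resulting graph is close to $\calH_0$ under the null and to $\calH_1$ under the alternative. A test violating the theorem, or its negation, would therefore violate Conjecture~\ref{conj:hpc}.
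\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Let $m=n$, $\rho=k/n$ and $\ell=\lceil2n^{1/3}\rceil$. Take a block $B_+$ of size $k\bmod\ell$ and a block $B_-$ of size $(n-k)\bmod\ell$. Divide the other vertices into full blocks of size $\ell$. Then $|\calI|\le\ell^2$. For a small fixed $\varepsilon\in(0,\beta-\frac23)$, use the partite source with
\[
K=\lfloor n^{1/3-\varepsilon}\rfloor,\qquad N=K\lceil n^{1/3}\rceil .
\]
Conjecture~\ref{conj:partite} applies to these parameters.

Split the full blocks as evenly as possible into groups $\calI_1,\dots,\calI_K$, of sizes $n_r\asymp n^{1/3+\varepsilon}$. Split $\lfloor k/\ell\rfloor$ as evenly as possible into integers $k_1,\dots,k_K$. Then
\[
k_r=\rho n_r+O(1)=(1+o(1))f,\qquad f=\frac k{\ell K}=n^{\beta-2/3+\varepsilon+o(1)}.
\]
For each vertex $v$ in part $r$ of the source, independently draw a uniform $k_r$-subset $\mathcal Q_v$ of $\calI_r$. Put $y_v=\one_{\mathcal Q_v}-\rho\one_{\calI_r}$, and let column $v$ of $P$ be
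\[
y_v+\big((1-\rho)e_+-\rho e_-\big)/K .
\]
A clique has one vertex in each part. Hence $\rho\one+P\one_\calC=e_++\sum_{v\in\calC}\one_{\mathcal Q_v}$, and we have a design.

We have $\|y_v\|^2\lesssim f$. The covariance of $y_v$ is at most $(2k_r/n_r)\Id$, and $\|\E y_v\|^2\lesssim1/n_r$. So $\|\E y_vy_v^\top\|\lesssim f/n_r$. Each part has $N/K\le n_r$ vertices, and different parts use disjoint coordinates. Applying \eqref{eq:chernoff} to each part shows that, with probability $1-o(1)$,
\begin{equation}\label{eq:design}
\Big\|\sum_{v\in[N]}y_vy_v^\top\Big\|\le fL^2 .
\end{equation}
Fix such a draw. Then $\|P\|\le L\sqrt f+\sqrt N/K$, so we may take
\[
\Lambda^2=n^{\beta-2/3+\varepsilon+o(1)},\qquad w=n^{\beta-2/3+o(1)}.
\]
The right side of \eqref{eq:main} is $n^{5\beta-7/3+6\varepsilon+o(1)}$, which is at most $d$ for small $\varepsilon$. Apply Proposition~\ref{prop:main} and permute the vertices uniformly. The output is close to $\calG_{d'}(n,q)$ under the null and to $\calG_d(n,k,q)$ under the alternative, which proves the theorem.
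\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:risk}]
Here $\alpha\ge6\beta-3>5\beta-\frac73$, so Theorem~\ref{thm:global} applies. Up to $o(1)$, the risk of any polynomial-time test equals its risk for $\calG(n,q)$ against $\calG_{d'}(n,q)$.

If $\lambda=0$, then $d'/n^3\to\infty$, and these two laws are close \cite{BDER16}. If $\lambda>0$, then $d'/n^3\to1/\lambda$. In that case Mao and Wee \cite[Thms.~2.2 and 2.3]{MW26} prove that
\[
1-\dTV\big(\calG(n,q),\calG_{d'}(n,q)\big)\to2\Phi\Big(-\kappa_q^3\sqrt{\lambda/24}\Big),
\]
and that a threshold test on the signed triangle count has this limiting risk. That test runs in polynomial time, so both assertions follow.
\end{proof}

\subsection{Hardness of recovery}

\begin{proof}[Proof of Theorem~\ref{thm:recover}(2)]
We treat the two designs together. For the design of Theorem~\ref{thm:detect}, put $y_v=e_v$ and $f=k/(\ell K)=1+o(1)$, so that \eqref{eq:design} holds there too.

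Suppose that, for some $\delta>0$ and infinitely many $n$, an efficient estimator has overlap at least $\delta$ with probability at least $\delta$. Run it on the output of the reduction and undo the permutation. Put
\[
u_a=|\widehat\calK\cap B_a|/\ell,\qquad\calV=\{v\in[N]:\langle y_v,u\rangle\ge\delta f/2\}.
\]
We have $\|u\|^2\le\sum_au_a\le Kf$. By \eqref{eq:design}, it is always true that $|\calV|\le s_0$, where $s_0=4KL^2/\delta^2$. If the overlap is at least $\delta$, then
\[
\sum_{v\in\calC}\langle y_v,u\rangle\ge\delta Kf-1-\rho Kf=(\delta-o(1))Kf .
\]
Each term is at most $(1+o(1))f$, so $|\calV\cap\calC|\ge\delta K/3$.

Define the excess of a vertex set $\calV'$ as the number of hyperedges it contains minus $\frac12\binom{|\calV'|}5$. By Hoeffding's inequality and a union bound, with probability $1-o(1)$ every set of at most $s_0$ vertices in the null hypergraph has excess at most $s_0^3L$ in absolute value. Adding the clique inserts all missing hyperedges of $\calV\cap\calC$. When the estimator succeeds, the excess of $\calV$ is therefore at least
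\[
\tfrac12\binom{\lceil\delta K/3\rceil}5-2s_0^3L .
\]
This exceeds $s_0^3L$, since $K$ grows as a power of $n$. The test that rejects when $\calV$ has excess above $s_0^3L$ thus has risk at most $1-\delta+o(1)$ along a subsequence. This contradicts the assumed conjecture.
\end{proof}

\section{Conclusion and Outlook}

Under planted clique assumptions, the computational gap for hidden geometry occurs at every exponent $\beta$ for which it was predicted. For $\beta>\frac23$, counting signed triangles is asymptotically the best efficient test. Several questions remain.

\begin{itemize}
\item The triangle $\beta\ge\frac12$, $6\beta-3<\alpha\le\frac32\beta$ is open. Our drift estimate sums noise over all $m$ vertices, which forces $d\gg m$. The subregion $d\ll k$, where the planted Gram matrix is singular, seems to need a different idea.
\item Theorem~\ref{thm:recover}(2) is probably not tight. The number of signed triangles at a single vertex suggests that efficient recovery stops at $d\approx k^4/n^2$.
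\item For vanishing $q$, Bok, Li and Yu \cite{BLY26} predict the computational threshold $d\approx k^6q^3/n^3$. Our reduction discards information when it thresholds a Gaussian matrix, and does not reach this value.
\end{itemize}

\appendix
\section{Proof of lemmata}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:tensor}]
For $1\le i\le5$, define a linear map $E_i$ by
\[
(E_iz)_{v_1\dots v_i}=\binom{K-r}{5-r}^{-1}\sum_{e\supseteq\{v_1,\dots,v_i\}}z_e,\qquad r=|\{v_1,\dots,v_i\}|,
\]
where $e$ ranges over the $5$-subsets of $[N]$. Since $|\calC|=K$, we have $E_i\theta=\one_\calC^{\otimes i}$. The sum has at most $N^{5-r}$ terms, and $\binom{K-r}{5-r}\gtrsim K^{5-r}$. By Cauchy--Schwarz,
\[
(E_iz)_{v_1\dots v_i}^2\lesssim(N/K^2)^{5-r}\sum_{e\supseteq\{v_1,\dots,v_i\}}z_e^2 .
\]
Each $e$ appears for $5^i$ tuples, and $N\ge K^2$. Hence $\|E_i\|^2\lesssim(N/K^2)^5$.

Now expand $(\rho\one+P\one_\calC)^{\otimes j}$. Up to the order of its factors, each term other than $(\rho\one)^{\otimes j}$ equals $(\rho\one)^{\otimes(j-i)}\otimes P^{\otimes i}E_i\theta$ for some $i\ge1$. Let $J_j$ be the sum of these linear maps of $\theta$. The norm bound follows from $\|\rho\one\|\le\rho\ell\le w$ and $\|P\|\le\Lambda\le w$.
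\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:copies}]
Let $\mu=1/L$ and $r(x)=2\wedge e^{\mu x-\mu^2/2}$, and put $\epsilon=1-\int r\varphi$. Then
\[
0\le\epsilon\le\pr\big(\calN(\mu,1)>\mu/2+L\log2\big)=\ell^{-\omega(1)}.
\]
Independently for each $5$-set, draw from the density $f_1=r\varphi/(1-\epsilon)$ if it is a hyperedge, and from $f_0=(2-r)\varphi/(1+\epsilon)$ if it is not. Rejection sampling from $\varphi$ does this within $\ell$ trials, except with probability $e^{-\Omega(\ell)}$.

In total variation, $f_1$ is within $O(\epsilon)$ of $\calN(\mu,1)$, and $(f_0+f_1)/2$ is within $O(\epsilon)$ of $\calN(0,1)$. There are $\ell^{O(1)}$ coordinates, so the resulting vector $H$ is close to $\calN(\mu\theta,\Id)$.

Stack $H$ on top of $T-1$ independent standard Gaussian rows. Multiply on the left by a $T\times T$ orthogonal matrix whose first column is $\one/\sqrt T$. If $H\sim\calN(\mu\theta,\Id)$, the new rows are independent with law $\calN(\mu\theta/\sqrt T,\Id)$. Multiplying them by $\sqrt T/\mu$ gives the required vectors.
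\end{proof}

\end{document}
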